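\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\newtheorem{prop}[theor]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\Til}{\mathcal{T}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\KL}{{\rm KL}}
\newcommand{\tmix}{t_{mix}}

\title[Regularized marginals and matchings of dense hypergraphs]{Regularized marginals, and optimal mixing for perfect matchings of dense hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We apply a truncation, analogous to the regularization of Tikhomirov and Youssef for the Modified log-Sobolev Inequality (MLSI), to the marginals of a random perfect matching. A marginal density can be made regular, with a parameter independent of the size of the system, at a cost bounded by the Dirichlet form. As an application, we consider a uniform hypergraph on $n$ vertices whose normalized minimum degree exceeds the asymptotic threshold for a perfect matching by a fixed $\varepsilon>0$. We show that the chain which rematches a bounded number of random edges has MLSI constant $\Theta(n)$ and mixing time $\Theta(n\log n)$. This yields a fully polynomial randomized approximation scheme for the number of perfect matchings in dense hypergraphs, and answers a question of Karpi\'nski, Ruci\'nski and Szyma\'nska. The results extend to $F$--factors for any fixed $F$ and to bounded weights, and they do not require the value of the threshold to be known.
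\end{abstract}

\maketitle

\section{Introduction}

Consider a reversible Markov generator $Q$ on a finite set $\Omega$, with stationary distribution $\pi$, and put $\Phi(x,y):=(x-y)\log\frac xy$. The {\it Modified log-Sobolev Inequality (MLSI)} with constant $\alpha$ states that every $f:\Omega\to(0,\infty)$ obeys
$$
\Ent_\pi f:=\Exp_\pi\Big[f\log\frac{f}{\Exp_\pi f}\Big]\leq\alpha\,\Dir(f,\log f),
$$
where $\Dir(f,\log f):=\frac12\sum_{\omega,\omega'}\pi(\omega)Q(\omega,\omega')\Phi(f(\omega),f(\omega'))$. It bounds the total variation mixing time of the continuous-time chain \cite{BT}:
\begin{equation}\label{eq: mix}
\tmix(Q,\delta)\leq\alpha\Big(\log\log\frac1{\min_\omega\pi(\omega)}+\log\frac1{2\delta^2}\Big),\qquad 0<\delta\leq\frac12.
\end{equation}
For chains on permutations and matchings, this bound can be sharp when the ordinary log-Sobolev inequality loses a logarithm.

A classical way to prove such inequalities is to reveal one coordinate at a time, and to bound the entropy of each marginal by the Dirichlet form \cite{LY,GQ,G}. For uniform permutations this works because a transposition maps one conditional measure exactly onto another. Without such a symmetry one has to combine several increments of $f$, and $\Phi$ satisfies no triangle inequality, even up to a constant. Tikhomirov and Youssef \cite{TY} removed this obstacle by replacing $f$ with a {\it regular} function, one whose ratios across transitions are bounded. On regular functions, different Dirichlet forms can be compared; see \cite{STY,SY} for later developments. Their regularity parameter is at least the number of neighbors of a state, and its logarithm enters the comparison.

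In this paper, we apply an analogous operation, a truncation, to a marginal of $f$ instead of $f$ itself. The regularity parameter then becomes a constant, and no logarithm is lost. This allows us to sample and count perfect matchings of dense hypergraphs. We first describe the method, and then turn to that problem.

Let $V$ be a set of $n=km$ vertices, where $k\geq2$, and let $\Til$ be a finite collection of {\it tiles}. A tile $e$ occupies a $k$--element set $V(e)\subset V$ and has a weight $w(e)>0$; distinct tiles may occupy the same set. A {\it tiling} of $U\subset V$ is a set of tiles whose vertex sets partition $U$. Its weight is the product of the weights of its tiles, and $Z(U)$ denotes the total weight of all tilings of $U$. Let $\Omega$ be the set of tilings of $V$, with the probability measure $\pi$ proportional to weight. We assume that $\Omega\neq\emptyset$ and that each tile belongs to some element of $\Omega$.

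For $\ell\leq m$, the {\it $\ell$--switch chain} selects, at rate one, $\ell$ uniformly random tiles of the current tiling. It replaces them with a tiling of their union, drawn proportionally to weight. The chain is reversible with respect to $\pi$. We write $Q_\ell$ for its generator and $\Dir_\ell$ for its Dirichlet form.

Let $M$ have law $\pi$, and list its tiles in a uniformly random order $e_1,\dots,e_m$. Denote the law of $(e_1,\dots,e_j)$ by $\pi_j$, and define the {\it marginals} of a function $f$ on $\Omega$ by
$$
f_j(e_1,\dots,e_j):=\Exp[f(M)\mid e_1,\dots,e_j].
$$
Set $A:=(e_1,\dots,e_\ell)$. Let $A'=(e_1',\dots,e_\ell')$ be the tiles which replace $A$ in a step of the chain, again in random order, and let $M'$ be the resulting tiling. The pairs $(M,A)$ and $(M',A')$ are exchangeable, and
$$
\Dir_\ell(f,\log f)=\tfrac12\,\Exp\,\Phi(f(M),f(M')).
$$
Norms of functions on $\Til$ are taken with respect to $\pi_1$.

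Given $B\geq2$, we call $Q_\ell$ {\it $B$--spreading} if there is an event $\Sc$ such that, almost surely, for every tile $e$,
\begin{equation}\label{eq: spreading}
\begin{gathered}
\Prob(e_1'=e\mid M)\geq\pi_1(e)/B,\\
\Prob(\Sc\mid M,e_1)\geq1/B,\qquad \Prob(\Sc,\ e_1=e\mid M')\leq B\,\pi_1(e).
\end{gathered}
\end{equation}
Informally, one step can create any tile, and one step can destroy a tile without leaving a trace of it. The {\it $K$--regularization} of a positive function $u$ on $\Til$ is $\min(K,\max(u,1/K))$. In the terminology of \cite{TY}, it is $K^2$--regular on the complete graph over $\Til$. Our first result bounds the cost of this operation.

\begin{theor}\label{th: reg}
Suppose that $Q_\ell$ is $B$--spreading, and let $K:=16B^4$. Let $f$ be a positive function with $\Exp_\pi f=1$, and let $g$ be the $K$--regularization of $f_1$. Then each of the three quantities
$$
\|f_1-g\|_1,\qquad \Ent_{\pi_1}f_1-\|g-1\|_2^2,\qquad \Ent_{\pi_1}f_1-\Exp_{\pi_1}[f_1\log g]
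$$
is at most $12B\,\Dir_\ell(f,\log f)$.
\end{theor}

For a regular marginal, the estimate we need reduces to a quadratic inequality. Call a function $a$ on $\Til$ {\it additive} if $a(e)=\sum_{v\in V(e)}\lambda(v)$ for some $\lambda:V\to\R$. For $\varphi:\Til\to\R$ and a tuple $X$ of tiles, let $\varphi(X)$ be the sum of $\varphi$ over $X$. Additive functions are conserved by the chain: $a(A)=a(A')$. The first hypothesis of the next theorem is a quantitative converse.

\begin{theor}\label{th: comparison}
For all $\ell$ and $B$ there are $\eta,\kappa\in(0,1)$ and $C>0$ with the following property. Suppose that $Q_\ell$ is $B$--spreading, and that
\begin{itemize}
\item[(i)] for every $\varphi:\Til\to\R$ there is an additive $a$ with $\|a\|_\infty\leq B\|\varphi\|_\infty$ and
$$
\|\varphi-a\|_2^2\leq B\,\Exp\big(\varphi(A)-\varphi(A')\big)^2+\eta\|\varphi\|_2^2;
$$
\item[(ii)] $\big\|\pi_\ell/\pi_1^{\otimes\ell}-1\big\|_{L^2(\pi_1^{\otimes\ell})}\leq\eta$.
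\end{itemize}
Then every positive function $f$ on $\Omega$ satisfies
\begin{equation}\label{eq: one step}
\Ent_{\pi_1}f_1\leq C\,\Dir_\ell(f,\log f)+\frac{1-\kappa}{\ell}\,\Ent_{\pi_\ell}f_\ell.
\end{equation}
\end{theor}

The coefficient of the last term in \eqref{eq: one step} is strictly smaller than $1/\ell$. When the inequality is summed over the successive revealed tiles, these terms add up to at most $(1-\kappa)\Ent_\pi f$, and can be absorbed into the left-hand side.

We now turn to the application. Fix integers $1\leq d<r$, and an $r$--uniform hypergraph (an {\it $r$--graph}) $F$ on $k\geq r$ vertices. An {\it $F$--factor} of an $r$--graph $G$ is a set of vertex-disjoint copies of $F$ which covers all vertices. When $F$ is a single edge, this is a perfect matching. Let $\delta_d(G)$ be the least number of edges containing a given $d$--element set of vertices. The {\it Dirac threshold} $\theta=\theta_d(F)$ is the infimum of those $t$ for which $\delta_d(G)\geq t\binom{n-d}{r-d}$ guarantees an $F$--factor, for all sufficiently large $n$ divisible by $k$. We call an $n$--vertex $r$--graph {\it $\varepsilon$--dense} if
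$$
\delta_d(G)\geq(\theta+\varepsilon)\binom{n-d}{r-d}.
$$
For perfect matchings, $\theta=1/2$ when $d=r-1$ \cite{RRS}, and $\theta=5/9$ when $(r,d)=(3,1)$ \cite{HPS}. For $K_k$--factors in graphs, $\theta=1-1/k$ \cite{HS}. In general the value of $\theta$ is not known, and we will not need it.

Following a proposal of Broder \cite{B}, Jerrum and Sinclair \cite{JS} obtained a fully polynomial randomized approximation scheme (FPRAS) for the number of perfect matchings in graphs of minimum degree at least $n/2$. Their canonical paths, like those in \cite{JSV}, rely on the decomposition of two matchings into alternating paths and cycles, which is not available when $r\geq3$. Karpi\'nski, Ruci\'nski and Szyma\'nska \cite{KRS} extended the method to a class of sparse hypergraphs, and asked for an FPRAS for perfect matchings in dense hypergraphs.

The closest results known to us give coarser approximations. Kwan, Safavi and Wang \cite{KSW}, extending work of Cuckler and Kahn \cite{CK}, determined the number of perfect matchings of an $\varepsilon$--dense hypergraph up to a factor $\exp(o(n))$. For the complete hypergraph with weights within a constant ratio of each other, Barvinok and Samorodnitsky \cite{BS} approximated the partition function up to a factor $n^{O(1)}$. Barvinok \cite{Ba} gave a quasi-polynomial scheme for permanents of tensors with entries close to one. As for switch chains, the complete graph is treated in \cite{DH}, and the connectivity and expansion of the switch graph under minimum degree conditions are studied in \cite{KL}.

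Below, the tiles are the copies of $F$ in $G$, so that $\Omega$ is the set of $F$--factors.

\begin{theor}\label{th: main}
Fix $F$, $d$, $\varepsilon>0$ and $W\geq1$. There is $\ell_0$ such that for every $\ell\geq\ell_0$ there is $C>0$ with the following property. Let $G$ be an $\varepsilon$--dense $r$--graph on $n\geq k\ell$ vertices, with $k$ dividing $n$, and let the copies of $F$ have weights in $[1,W]$. Then $(\Omega,\pi,Q_\ell)$ satisfies the MLSI with constant $Cn$.
\end{theor}

\begin{cor}\label{cor: mixing}
In the setting of Theorem~\ref{th: main}, $\tmix(Q_\ell,\delta)\leq C'n\log(n/\delta)$ for all $\delta\in(0,1/2]$, where $C'$ depends only on $F,d,\varepsilon,W,\ell$.
\end{cor}

\begin{cor}\label{cor: fpras}
For fixed $F,d,\varepsilon,W$, there is an FPRAS for the total weight of the $F$--factors of an $\varepsilon$--dense $r$--graph with rational weights in $[1,W]$. In particular, there is an FPRAS for the number of perfect matchings in $r$--graphs with $\delta_{r-1}(G)\geq(1/2+\varepsilon)n$, and for the number of $K_k$--factors in graphs of minimum degree at least $(1-1/k+\varepsilon)n$.
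\end{cor}

The orders $n$ and $n\log n$ cannot be improved (Proposition~\ref{prop: lower}). To our knowledge, the mixing bound is new even for perfect matchings of graphs. Corollary~\ref{cor: fpras} also replaces the polynomial factor of \cite{BS} with an arbitrarily small relative error, using randomness.

Our argument needs the margin $\varepsilon$, and we make no attempt to optimize $\ell_0$. It also says nothing below the Dirac threshold. For $r\geq3$, deciding whether an $r$--graph with $\delta_{r-1}(G)\geq tn$ has a perfect matching is NP-complete when $t<1/r$ \cite{Sz}, and takes polynomial time when $t>1/r$ \cite{KKM}. We leave open whether an FPRAS exists for $1/r<t\leq1/2$.

Theorems~\ref{th: reg} and~\ref{th: comparison} are proved in Sections~\ref{sec: reg} and~\ref{sec: comparison}. In Section~\ref{sec: dense} we check their hypotheses for dense hypergraphs, and deduce Theorem~\ref{th: main} and its corollaries.

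\section{MLSI and regularization of marginals}\label{sec: reg}

We start with the scalar inequalities used in this section and the next. Put $\psi(x):=x\log x-x+1$. Then $0\leq\psi(x)\leq(x-1)^2$. For every positive function $u$ on a probability space we have $\Ent\,u=\Exp\psi(u)-\psi(\Exp u)$, and therefore
\begin{equation}\label{eq: psi}
\Ent\,u\leq\Exp\,\psi(u),\quad\text{with equality if }\Exp u=1.
\end{equation}

\begin{lemma}\label{l: scalar}
For all $x,y>0$ and $t\in\R$,
$$
\Phi(x,y)\geq x\log\frac xy-x+y\geq\max\big((\sqrt x-\sqrt y)^2,\ tx-\exp(t)\,y\big).
$$
\end{lemma}
\begin{proof}
The middle expression is $y\psi(x/y)$, and $\Phi(x,y)=y\psi(x/y)+x\psi(y/x)$. This gives the first inequality. Further, $y\psi(x/y)=\sup_t\big(tx-(\exp(t)-1)y\big)$, which gives the bound involving $t$. The remaining bound follows from $\log\frac xy\geq2(1-\sqrt{y/x})$.
\end{proof}

The next lemma shows that very large and very small values of a marginal force the Dirichlet form to be large.

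\begin{lemma}\label{l: tails}
Under the assumptions of Theorem~\ref{th: reg},
$$
\Exp_{\pi_1}\big[f_1\log f_1\,{\bf 1}_{\{f_1>K\}}\big]+\pi_1(f_1<1/K)\leq12B\,\Dir_\ell(f,\log f).
$$
\end{lemma}
\begin{proof}
Denote the two terms on the left by $I_+$ and $I_-$, and write $\Dir:=\Dir_\ell(f,\log f)$.

Since $\Phi\geq0$, we may restrict the expectation defining $\Dir$ to the event $\Sc\cap\{f_1(e_1)>K\}$. On this event we apply Lemma~\ref{l: scalar} with $x=f(M)$, $y=f(M')$ and $t=\frac12\log f_1(e_1)$. We estimate the positive term by conditioning on $(M,e_1)$, and the negative term by conditioning on $M'$. The last two bounds in \eqref{eq: spreading}, together with $\Exp f(M')=1$, give
$$
2\Dir\geq\frac{I_+}{2B}-B\,\Exp_{\pi_1}\big[\sqrt{f_1}\,{\bf 1}_{\{f_1>K\}}\big]\geq\Big(\frac1{2B}-\frac B{\sqrt K}\Big)I_+=\frac{I_+}{4B}.
$$

Next, restrict the expectation to the event $\mathcal N:=\{f_1(e_1')<1/K\}$, and take $t=1$. By the first bound in \eqref{eq: spreading}, $\Exp[f(M){\bf 1}_{\mathcal N}]\geq I_-/B$. By exchangeability, $\Exp[f(M')\mid e_1']=f_1(e_1')$, so $\Exp[f(M'){\bf 1}_{\mathcal N}]\leq I_-/K$. Hence
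$$
2\Dir\geq\Big(\frac1B-\frac3K\Big)I_-\geq\frac{I_-}{2B}.
$$
Adding the bounds $I_+\leq8B\Dir$ and $I_-\leq4B\Dir$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th: reg}]
The three quantities are the $\pi_1$--expectations of
$$
|f_1-g|,\qquad\psi(f_1)-(g-1)^2,\qquad f_1\log(f_1/g).
$$
Each of these functions is at most $0$ where $1/K\leq f_1\leq K$, at most $f_1\log f_1$ where $f_1>K$, and at most $1$ where $f_1<1/K$. Now apply Lemma~\ref{l: tails}.
\end{proof}

\section{A comparison technique for marginals}\label{sec: comparison}

In this section we prove Theorem~\ref{th: comparison}. The argument is a quantitative form of the classical identification of equilibria in Boltzmann's $H$--theorem. If $\Ent_{\pi_\ell}f_\ell$ is close to $\ell\,\Ent_{\pi_1}f_1$, then $f_\ell$ is nearly a product. If the Dirichlet form is also small, then the logarithm of a factor in this product is nearly conserved, and hence nearly additive. But the expectation of an additive function does not depend on $f$, and this forces $f_1$ to be nearly constant. Regularization gives these steps constants which do not depend on $n$.

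Assume the hypotheses of the theorem, with $\eta\in(0,1)$ to be chosen at the end. Constants in this section depend only on $\ell$ and $B$. By homogeneity we may take $\Exp_\pi f=1$. Let $g$ be the $K$--regularization of $f_1$, with $K=16B^4$, and set
\begin{gather*}
\varphi:=\log g,\qquad\sigma:=\|g-1\|_2,\qquad\Gamma(A):=\prod_{i=1}^\ell g(e_i),\qquad\Dir:=\Dir_\ell(f,\log f),\\
\Delta:=\Ent_{\pi_\ell}f_\ell-\ell\,\Ent_{\pi_1}f_1,\qquad H:=\Exp\Big(\sqrt{f_\ell(A)}-\sqrt{\Gamma(A)}\Big)^2.
\end{gather*}
We make no assumption on the sign of $\Delta$.

\begin{lemma}\label{l: product}
We have $H\leq\Delta+C\Dir+C\eta\sigma^2$.
\end{lemma}
\begin{proof}
Write $g=b+h$ with $b:=\Exp_{\pi_1}g$. Then $0<b\leq K$ and $\|h\|_2\leq\sigma\leq K$, while $|b-1|\leq12B\Dir$ by Theorem~\ref{th: reg}. Expand
$$
\Exp\,\Gamma(A)=\sum_{I\subset[\ell]}b^{\ell-|I|}\,\Exp\prod_{i\in I}h(e_i).
$$
The terms with $|I|=1$ vanish. For $|I|\geq2$, the product has mean zero under $\pi_1^{\otimes\ell}$. By hypothesis (ii) and the Cauchy--Schwarz inequality, its mean under $\pi_\ell$ is at most $\eta\|h\|_2^{|I|}\leq C\eta\sigma^2$ in absolute value. Thus $\Exp\,\Gamma(A)\leq1+C\Dir+C\eta\sigma^2$. By Lemma~\ref{l: scalar},
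$$
H\leq\Exp_{\pi_\ell}\Big[f_\ell\log\frac{f_\ell}\Gamma-f_\ell+\Gamma\Big]=\Ent_{\pi_\ell}f_\ell-\ell\,\Exp_{\pi_1}[f_1\log g]-1+\Exp\,\Gamma(A).
$$
It remains to use the third bound of Theorem~\ref{th: reg}.
\end{proof}

The function $\Gamma$ takes values in $[K^{-\ell},K^\ell]$, so the increments of $\log\Gamma$ and $\sqrt\Gamma$ are comparable. This is what permits the following comparison of Dirichlet forms.

\begin{lemma}\label{l: forms}
We have $\Exp(\varphi(A)-\varphi(A'))^2\leq C(\Dir+H)$.
\end{lemma}
\begin{proof}
Conditionally on the union of the tiles of $A$, the tuple $A$, the tuple $A'$ and the rest of $M$ are independent. Therefore $\Exp[f(M)\mid A,A']=f_\ell(A)$ and $\Exp[f(M')\mid A,A']=f_\ell(A')$. Lemma~\ref{l: scalar} and the joint convexity of $\Phi$ give
$$
\Exp\Big(\sqrt{f_\ell(A)}-\sqrt{f_\ell(A')}\Big)^2\leq\Exp\,\Phi(f_\ell(A),f_\ell(A'))\leq2\Dir.
$$
Since $A$ and $A'$ have the same law, it follows that
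$$
\Exp\Big(\sqrt{\Gamma(A)}-\sqrt{\Gamma(A')}\Big)^2\leq6\Dir+6H.
$$
Finally, $\varphi(A)=\log\Gamma(A)$, and $|\log x-\log y|\leq2K^{\ell/2}|\sqrt x-\sqrt y|$ for $x,y\geq K^{-\ell}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th: comparison}]
Let $a$ be the additive function given by hypothesis (i) for $\varphi=\log g$, so that $\|a\|_\infty\leq B\log K$. The sum of $a$ over a tiling of $V$ does not depend on the tiling. Hence $\Exp[a(e_1)\mid M]$ is constant, and
$$
\Exp_{\pi_1}[f_1a]=\Exp[f(M)\,a(e_1)]=\Exp_{\pi_1}a.
$$
On $[1/K,K]$ we have $(x-1)\log x\geq(x-1)^2/K$. Using also the first bound of Theorem~\ref{th: reg}, we obtain
\begin{align*}
\frac{\sigma^2}K\leq\Exp_{\pi_1}[(g-1)\varphi]&=\Exp_{\pi_1}[(g-1)(\varphi-a)]+\Exp_{\pi_1}[(g-f_1)a]\\
&\leq\sigma\|\varphi-a\|_2+C\Dir.
\end{align*}
Thus $\sigma^2\leq K^2\|\varphi-a\|_2^2+C\Dir$. Since $\|\varphi\|_2\leq K\sigma$, hypothesis (i) and Lemmas~\ref{l: forms} and~\ref{l: product} yield
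$$
\sigma^2\leq C_1\Delta+C_2\Dir+C_3\eta\sigma^2,
$$
where $C_1,C_2,C_3\geq1$ do not depend on $\eta$. Choose $\eta:=1/(2C_3)$. The second bound of Theorem~\ref{th: reg} now gives
$$
\Ent_{\pi_1}f_1\leq\sigma^2+12B\Dir\leq2C_1\big(\Ent_{\pi_\ell}f_\ell-\ell\,\Ent_{\pi_1}f_1\big)+C\Dir.
$$
Rearranging, we get \eqref{eq: one step} with $\kappa=1/(1+2C_1\ell)$.
\end{proof}

\section{MLSI for the switch chain on dense hypergraphs}\label{sec: dense}

\subsection{Preliminaries}
Fix $F$, $d$, $W$ and a parameter $\gamma>0$. Until Subsection~\ref{ss: proof}, $G$ is a $\gamma$--dense $r$--graph on a set $V$ of size $n$, and the tiles are the copies of $F$ in $G$, with weights in $[1,W]$. Constants, including those implicit in $O(\cdot)$ and $\asymp$, may depend on $F,d,W,\gamma$ and on the size of the switch, but not on $G$ or on the weights. We call a set $U\subset V$ {\it $\gamma'$--dense} if the induced hypergraph $G[U]$ is. By the definition of $\theta$, every sufficiently large $\gamma/2$--dense set of size divisible by $k$ has a tiling.

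We use the threshold only through small random subsets, as in \cite{FK}. It matters that in the next lemma the partition is arbitrary, so that it can be given by any prescribed tiling.

\begin{lemma}\label{l: inherit}
There are $c_0>0$ and $s_0$ with the following property. Let $S\subset V$ have at most $k^2$ elements, and let $V\setminus S$ be partitioned into $p$ parts of a common size $q\leq k$. For $s_0\leq s\leq p$, let $U$ be the union of $S$ and $s$ uniformly chosen parts. With probability at least $1-\exp(-c_0s)\geq1/2$, every set obtained from $U$ by deleting at most $k^2$ vertices is $\gamma/2$--dense, and has a tiling if its size is divisible by $k$.
\end{lemma}
\begin{proof}
Put $t:=r-d$. Fix a $d$--element set $D\subset V$, and condition on $D\subset U$. If $D$ meets $j$ parts, then the other $s-j$ chosen parts are a uniform sample from the remaining $p-j$. For all but $O(n^{t-1})$ of the edges containing $D$, the other $t$ vertices lie in $t$ distinct remaining parts. Each such edge is contained in $U$ with probability at least $((s-r)/p)^t$. Since $n\geq qp$ and $|U|\leq qs+k^2$, the conditional mean of the degree of $D$ in $G[U]$ is at least
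$$
\big(\theta+\gamma-O(1/s)\big)\frac{|U|^t}{t!}.
$$
Exchanging one chosen part for another changes this degree by $O(s^{t-1})$. By Azuma's inequality for sampling without replacement, the degree is less than $(\theta+3\gamma/4)|U|^t/t!$ with conditional probability at most $\exp(-cs)$, provided $s_0$ is large. Summing over $D$, we see that $U$ contains a $d$--element set of such small degree with probability at most $\binom{|U|}d\exp(-cs)$. Deleting at most $k^2$ vertices changes each degree by $O(s^{t-1})$. The lemma follows on increasing $s_0$.
\end{proof}

From now on, $n=km$ is assumed to be large.

\begin{lemma}\label{l: marginals}
Every vertex lies in $\asymp n^{k-1}$ tiles. For each fixed $j$, and all pairwise disjoint tiles $x_1,\dots,x_j$, we have $\pi_j(x_1,\dots,x_j)\asymp n^{-kj}$. In particular, every tile belongs to a tiling of $V$.
\end{lemma}
\begin{proof}
Fix $v\in V$, and add to it $ks_0-1$ uniformly random vertices. By Lemma~\ref{l: inherit}, the resulting set contains a tile through $v$ with probability at least $1/2$. It contains a given tile through $v$ with probability $O(n^{1-k})$. This proves the lower bound on the number of tiles through $v$, and the upper bound is trivial.

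We next show by a switching argument that
\begin{equation}\label{eq: swap}
Z(V\setminus X)\leq C\,Z(V\setminus X')\quad\text{for all $k$--element sets }X,X'\subset V.
\end{equation}
It suffices to treat the case where $X'$ is obtained from $X$ by replacing a vertex $v$ with a vertex $v'\notin X$. Take a tiling $N$ of $V\setminus X$, and let $e$ be its tile through $v'$. Choose $s_0$ of the other $m-2$ tiles of $N$, and let $U$ be their union with $X\cup V(e)$. By Lemma~\ref{l: inherit}, for at least half of the choices the set $U\setminus X'$ has a tiling. Substituting it for $e$ and the chosen tiles produces a tiling $N'$ of $V\setminus X'$, of weight comparable to that of $N$. One of the $s_0+1$ new tiles contains $v$, so a given $N'$ is produced at most $C\binom{m-2}{s_0}$ times. This proves \eqref{eq: swap}.

Now $\pi_1(e)=w(e)Z(V\setminus V(e))/(mZ(V))$, so all values of $\pi_1$ are comparable. There are $\asymp n^k$ tiles, which gives the claim for $j=1$. For general $j$, reveal the tiles one at a time, and apply the case $j=1$ to the set of uncovered vertices, which is $\gamma/2$--dense.
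\end{proof}

We can already see that our bounds have the right order.

\begin{prop}[Lower bounds]\label{prop: lower}
For fixed $\ell\geq2$ and large $n$, we have $\tmix(Q_\ell,1/4)\geq cn\log n$, and the MLSI constant of $Q_\ell$ is at least $cn$.
\end{prop}
\begin{proof}
Start the chain at a tiling $M_0$, and let $N$ be the number of tiles of $M_0$ which have not been selected by time $t=(m\log m)/(2\ell)$. A given tile is selected at rate $\ell/m$, and at least one of two given tiles is selected at rate $2\ell/m-O(m^{-2})$. Thus $\Exp N=\sqrt m$ and $\Exp N^2=(1+o(1))m$. With probability $1-o(1)$, the chain at time $t$ therefore shares at least $\sqrt m/2$ tiles with $M_0$. On the other hand, $\Exp_\pi|M\cap M_0|=O(n^{2-k})=O(1)$ by Lemma~\ref{l: marginals}. This proves the first claim. The second follows from \eqref{eq: mix}, since $\log(1/\min\pi)=O(n\log n)$.
\end{proof}

\subsection{Spreading}

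\begin{lemma}\label{l: spreading}
For each sufficiently large fixed $L$ there is $B$ such that $Q_L$ is $B$--spreading for all large $n$.
\end{lemma}
\begin{proof}
Let $U$ be the union of $e_1,\dots,e_L$. If $U$ has a given tiling, then $A'$ equals any prescribed ordering of it with conditional probability at least $c$. Recall also that $\pi_1(e)\asymp n^{-k}$.

Fix $M$ and a tile $e$. At most $k$ tiles of $M$ meet $e$, and all of them are among the first $L$ with probability at least $m^{-k}$. Given this, Lemma~\ref{l: inherit} shows that $U\setminus V(e)$ has a tiling with probability at least $1/2$. Hence $\Prob(e_1'=e\mid M)\geq cn^{-k}$.

Let $\Sc$ be the event that the vertices of $e_1$ lie in $k$ distinct tiles of $M'$. Given $M$ and $e_1$, the conclusion of Lemma~\ref{l: inherit} holds for $U$ with probability at least $1/2$. In that case, by Lemma~\ref{l: marginals} applied to $G[U]$, each vertex of $U$ lies in at least $c'|U|^{k-1}$ tiles within $U$, where $c'$ does not depend on $L$. Only $O(|U|^{k-2})$ of these contain a second prescribed vertex. For large $L$, we can therefore greedily choose $k$ disjoint tiles within $U$, each containing exactly one vertex of $e_1$. They cover $k^2$ vertices, so the rest of $U$ has a tiling. Hence $\Prob(\Sc\mid M,e_1)\geq c$.

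Finally, given $M'$, the tuple $A'$ consists of $L$ uniformly random tiles of $M'$. The event $\Sc\cap\{e_1=e\}$ requires $A'$ to contain $k$ prescribed distinct tiles. Its conditional probability is thus $O(n^{-k})$.
\end{proof}

We fix $s\geq s_0+1$ so large that Lemma~\ref{l: spreading} applies to
$$
L:=ks+1.
$$
In the next two subsections, $A$ and $A'$ refer to the $L$--switch chain.

\subsection{Connectors and additive functions}
We verify hypothesis (i) using the absorbing configurations of Lo and Markstr\"om \cite{LM}, which belong to the absorbing method of \cite{RRS}. Here we average over them.

\begin{defi}
Let $u,v\in V$, possibly equal. A {\it connector} for $(u,v)$ is a triple $(R,Y,Y')$, where $R\subset V\setminus\{u,v\}$ has $ks-1$ elements, $Y$ is a tiling of $R\cup\{u\}$, and $Y'$ is a tiling of $R\cup\{v\}$. The tiles of $Y$ and of $Y'$ are listed in a specified order.
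\end{defi}

By Lemma~\ref{l: inherit}, at least half of the sets $R$ support a connector. So every pair $(u,v)$ has $\asymp n^{ks-1}$ connectors.

\begin{prop}\label{prop: additive}
For every $\varphi:\Til\to\R$ there is $\lambda:V\to\R$ with $\|\lambda\|_\infty\leq C\|\varphi\|_\infty$, such that the additive function $a(e)=\sum_{v\in V(e)}\lambda(v)$ satisfies
$$
\|\varphi-a\|_2^2\leq C\,\Exp\big(\varphi(A)-\varphi(A')\big)^2+\frac Cn\|\varphi\|_2^2.
$$
\end{prop}
\begin{proof}
Draw independent tiles $x,x'$ from $\pi_1$. List their vertices in independent uniformly random orders, as $v_1,\dots,v_k$ and $u_1,\dots,u_k$ respectively. For each $i$, independently choose a uniform connector $(R_i,Y_i,Y_i')$ for $(u_i,v_i)$. Form the $L$--tuples of tiles
$$
X:=(x,Y_1,\dots,Y_k),\qquad X':=(x',Y_1',\dots,Y_k'),
$$
and put $\xi:=\varphi(X)-\varphi(X')$. Define
$$
\lambda(v):=\frac1k\Exp_{\pi_1}\varphi+\Exp\big[\varphi(Y_1')-\varphi(Y_1)\mid v_1=v\big].
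$$
Then $\|\lambda\|_\infty\leq(2s+1)\|\varphi\|_\infty$. The vertices $u_i$ have a common law and are independent of $x$ and its ordering. Consequently $\Exp[\xi\mid x]=\varphi(x)-a(x)$, and
$$
\|\varphi-a\|_2^2\leq\Exp\,\xi^2.
$$

To an outcome of this experiment we attach the list formed by the $v_i$, the $u_i$, and the elements of $R_1,\dots,R_k$. The list has $2k+k(ks-1)=kL$ entries, and determines the outcome up to $O(1)$ possibilities. Each outcome has probability $O(n^{-kL})$. Let $\mathcal D$ be the event that all entries are distinct.

On $\mathcal D$, the tuples $X$ and $X'$ are ordered tilings of the same set. By Lemma~\ref{l: marginals}, $(A,A')$ equals any given pair of this kind with probability at least $cn^{-kL}$. Hence
$$
\Exp[\xi^2{\bf 1}_{\mathcal D}]\leq C\,\Exp\big(\varphi(A)-\varphi(A')\big)^2.
$$
Now prescribe that a given position of $X$ or $X'$ is occupied by a given tile $e$. This fixes $k$ distinct entries of the list, up to $O(1)$ possibilities. A repetition must involve a further entry, so together with $\mathcal D^c$ this prescription has probability $O(n^{-k-1})=O(\pi_1(e)/n)$. Since $\xi$ is a signed sum of $2L$ values of $\varphi$, we conclude that $\Exp[\xi^2{\bf 1}_{\mathcal D^c}]\leq C\|\varphi\|_2^2/n$.
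\end{proof}

\subsection{Asymptotic independence}
For hypothesis (ii) we use the pinning argument of Montanari \cite{M} and of Raghavendra and Tan \cite{RT}: after conditioning on a few tiles, the next ones are nearly independent. Proposition~\ref{prop: additive} then shows that their law hardly depends on what was conditioned on.

\begin{prop}\label{prop: chaos}
As $n\to\infty$, we have $\|\pi_L/\pi_1^{\otimes L}-1\|_{L^2(\pi_1^{\otimes L})}\to0$, uniformly over $\gamma$--dense $G$ and weights in $[1,W]$.
\end{prop}
\begin{proof}
Write $|\mu-\mu'|$ for the $\ell_1$--distance between measures, and $\KL$ for relative entropy. The ratio $\pi_L/\pi_1^{\otimes L}$ is bounded by Lemma~\ref{l: marginals}, so it is enough to prove that $|\pi_L-\pi_1^{\otimes L}|\to0$. Fix an integer $J$. In this proof, constants do not depend on $J$, and $o(1)$ refers to $n\to\infty$ with $J$ fixed.

Let $\rho$ be the probability measure on $\Til$ proportional to $w$; thus $\rho(e)\asymp n^{-k}$. For $\tau=(e_1,\dots,e_j)$ with $j\leq J+L$, let $\pi_i^\tau$ be the conditional law of $(e_{j+1},\dots,e_{j+i})$ given $\tau$. The set $V_\tau$ of vertices not covered by $\tau$ is $\gamma/2$--dense for large $n$. By Lemma~\ref{l: marginals}, the density $\pi_1^\tau/\rho$ lies between $c$ and $C$ on the tiles within $V_\tau$. It vanishes on the other tiles, whose $\rho$--measure is $o(1)$.

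Put $h_j:=\Exp\,\KL(\pi_1^\tau\,\|\,\rho)$, so that $0\leq h_j\leq C$. By exchangeability and convexity, $h_j$ is nondecreasing in $j$. By the chain rule,
$$
\Exp\,\KL\big(\pi_L^\tau\,\|\,(\pi_1^\tau)^{\otimes L}\big)=\sum_{i=0}^{L-1}(h_{j+i}-h_j).
$$
The sum of these quantities over $0\leq j<J$ is at most $CL^2$. By Pinsker's inequality, we can fix $j<J$ for which
$$
\zeta(\tau):=\big|\pi_L^\tau-(\pi_1^\tau)^{\otimes L}\big|\quad\text{satisfies}\quad\Exp\,\zeta(\tau)\leq CJ^{-1/2}.
$$

For each value of $\tau$, let $\varphi_\tau:=\log(\pi_1^\tau/\rho)$ on the tiles within $V_\tau$, and $\varphi_\tau:=0$ elsewhere. Then $\|\varphi_\tau\|_\infty\leq C$. For an ordered $L$--tuple $X$ of disjoint tiles within $V_\tau$, the ratio $p_\tau(X):=\pi_L^\tau(X)/\rho^{\otimes L}(X)$ depends only on the union of the tiles. If $X,X'$ are two such tuples with the same union, we therefore have
$$
\big(\varphi_\tau(X)-\varphi_\tau(X')\big)^2\leq C\big|\exp\varphi_\tau(X)-p_\tau(X)\big|+C\big|\exp\varphi_\tau(X')-p_\tau(X')\big|.
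$$
Keep $\tau$ fixed, and average over $(X,X')$ distributed as $(A,A')$. Both tuples have law $\pi_L\leq C\rho^{\otimes L}$, and they lie within $V_\tau$ with probability $1-o(1)$. Also, $\exp\varphi_\tau(X)$ is the density of $(\pi_1^\tau)^{\otimes L}$ with respect to $\rho^{\otimes L}$ on such tuples. So the average of the left-hand side is at most $C\zeta(\tau)+o(1)$. Proposition~\ref{prop: additive} provides an additive function $a_\tau$, with $\|\lambda\|_\infty\leq C$, such that
$$
\|\varphi_\tau-a_\tau\|_2\leq C\zeta(\tau)^{1/2}+o(1).
$$

Let $\tau'$ be an independent copy of $\tau$. The mean of an additive function under $\pi_1^\tau$ is $\frac1{m-j}\sum_{v\in V_\tau}\lambda(v)$. Hence the means of $a_\tau-a_{\tau'}$ under $\pi_1^\tau$ and $\pi_1^{\tau'}$ differ by $o(1)$. Using $\Phi(x,y)\geq c(x-y)^2$ for bounded positive $x,y$, we get
\begin{align*}
c\,\big|\pi_1^\tau-\pi_1^{\tau'}\big|^2&\leq\sum_e\big(\pi_1^\tau(e)-\pi_1^{\tau'}(e)\big)\big(\varphi_\tau(e)-\varphi_{\tau'}(e)\big)+o(1)\\
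&\leq C\|\varphi_\tau-a_\tau\|_2+C\|\varphi_{\tau'}-a_{\tau'}\|_2+o(1).
\end{align*}
It follows that $\Exp|\pi_1^\tau-\pi_1^{\tau'}|\leq CJ^{-1/8}+o(1)$. By exchangeability, $\pi_1=\Exp\,\pi_1^{\tau'}$ and $\pi_L=\Exp\,\pi_L^\tau$. Therefore
$$
\big|\pi_L-\pi_1^{\otimes L}\big|\leq\Exp\,\zeta(\tau)+L\,\Exp\big|\pi_1^\tau-\pi_1\big|\leq CJ^{-1/8}+o(1).
$$
Since $J$ was arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{th: main}}\label{ss: proof}
Apply the preceding results with $\gamma=\varepsilon/2$. Lemma~\ref{l: spreading} and Propositions~\ref{prop: additive} and~\ref{prop: chaos} verify the hypotheses of Theorem~\ref{th: comparison} for $Q_L$, with a fixed $B$ and with $\eta$ as small as we wish once $n$ is large. So there are $\kappa,C_1>0$ and $m_0$ such that
\begin{equation}\label{eq: dense step}
\Ent_{\pi_1}f_1\leq C_1\Dir_L(f,\log f)+\frac{1-\kappa}L\,\Ent_{\pi_L}f_L
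\end{equation}
holds for every positive $f$, in every $\varepsilon/2$--dense $r$--graph whose number of vertices is divisible by $k$ and at least $km_0$. Now let $c_0,s_0$ be given by Lemma~\ref{l: inherit} for $\gamma=\varepsilon$, and choose $\ell_0\geq\max(L,m_0,s_0)$ such that
$$
\sum_{i\geq\ell_0}\exp(-c_0i)\leq\frac\kappa2.
$$

Let $G$ be $\varepsilon$--dense, let $\ell_0\leq\ell\leq m$, and let $f>0$ satisfy $\Exp_\pi f=1$. For $0\leq j<m$, put
$$
D_j:=\Exp\,\Ent(f_{j+1}\mid e_1,\dots,e_j)\geq0,\qquad\text{so that}\qquad\Ent_\pi f=\sum_{j<m}D_j.
$$
Let $V_j$ be the set of vertices not covered by $e_1,\dots,e_j$. Given these tiles, the remaining ones form a randomly ordered tiling of $V_j$, drawn proportionally to weight.

Fix $j<m-\ell$, and let $\mathcal B_j$ be the event that $V_j$ is not $\varepsilon/2$--dense. This event is determined by $e_1,\dots,e_j$. Given $M$, the set $V_j$ is the union of $m-j$ uniformly random tiles of $M$, so Lemma~\ref{l: inherit} gives $\Prob(\mathcal B_j\mid M)\leq\exp(-c_0(m-j))$. By \eqref{eq: psi} and Jensen's inequality, the contribution of $\mathcal B_j$ to $D_j$ is at most
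$$
\Exp\big[{\bf 1}_{\mathcal B_j}\psi(f(M))\big]\leq\exp(-c_0(m-j))\,\Ent_\pi f.
$$
Outside $\mathcal B_j$ we apply \eqref{eq: dense step} in $G[V_j]$. The conditional Dirichlet form corresponds to resampling $e_{j+1},\dots,e_{j+L}$, so its expectation is $\Dir_L(f,\log f)$. The conditional entropy of $f_{j+L}$ has expectation $D_j+\dots+D_{j+L-1}$. Hence
$$
D_j\leq C_1\Dir_L(f,\log f)+\frac{1-\kappa}L\sum_{i=0}^{L-1}D_{j+i}+\exp(-c_0(m-j))\,\Ent_\pi f.
$$

For the last $\ell$ terms we use the inequality $\Ent\,u\leq{\rm Cov}(u,\log u)$, which follows from Jensen's inequality. It gives
$$
\sum_{j\geq m-\ell}D_j=\Exp\,\Ent(f\mid e_1,\dots,e_{m-\ell})\leq\Dir_\ell(f,\log f).
$$
Summing over all $j$, we arrive at
$$
\frac\kappa2\,\Ent_\pi f\leq C_1m\,\Dir_L(f,\log f)+\Dir_\ell(f,\log f).
$$
Finally, condition on the last $m-\ell$ tiles. The uncovered set has a bounded number of tilings, and a step of the $\ell$--switch chain produces each of them with probability bounded below. This includes all tilings which can be reached by resampling only the first $L$ tiles. Therefore $\Dir_L(f,\log f)\leq C\,\Dir_\ell(f,\log f)$, with $C$ depending only on $k,\ell,W$. The theorem follows. \qed

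\subsection{Proofs of the corollaries}
Corollary~\ref{cor: mixing} follows from \eqref{eq: mix}, since $\log(1/\min\pi)=O(n\log n)$. For Corollary~\ref{cor: fpras} we use the usual reduction of counting to sampling \cite{JVV}. We need a starting state, and an order of reduction which preserves density.

\begin{proof}[Proof of Corollary~\ref{cor: fpras}]
We may assume that $k$ divides $n$. Let $s_1$ be a large constant. Sets with at most $ks_1$ vertices are handled by exhaustive search.

To find a tiling, order $V$ uniformly at random, and let $U_j$ consist of its first $kj$ vertices. By Lemma~\ref{l: inherit}, with probability at least $0.99$ all the sets $U_j$ with $j\geq s_1$ are $\varepsilon/2$--dense. Find a tiling of $U_{s_1}$ by exhaustive search. Given a tiling of $U_j$, apply Lemma~\ref{l: inherit} in $G[U_{j+1}]$, with $\gamma=\varepsilon/2$ and $S=U_{j+1}\setminus U_j$. It shows that the union of $S$ with some $s_0$ of the current tiles has a tiling. We can find these tiles in polynomial time, and so obtain a tiling of $U_{j+1}$. Eventually we reach a tiling of $V$.

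List the tiles of this tiling in a uniformly random order $x_1,\dots,x_m$, and let $V_j$ be the set not covered by the first $j$ of them. With probability at least $0.99$, all the sets $V_j$ with $j\leq m-s_1$ are $\varepsilon/2$--dense. Let $p_j$ be the probability that a tiling of $V_j$, drawn proportionally to weight, contains $x_{j+1}$. Then
$$
Z(V)=Z(V_{m-s_1})\prod_{j<m-s_1}\frac{w(x_{j+1})}{p_j},
$$
and $p_j\geq cn^{1-k}$ by Lemma~\ref{l: marginals}. We sample tilings of $V_j$ by running the switch chain from $\{x_{j+1},\dots,x_m\}$, using Corollary~\ref{cor: mixing} with $\varepsilon/2$ in place of $\varepsilon$. Let $\beta\in(0,1)$ be the required relative error. By Chernoff's bound, a number of samples polynomial in $n$ and $1/\beta$, each with inverse polynomial error in total variation, determines all the $p_j$ to relative error $\beta/(4m)$ with probability at least $0.99$. The product formula then gives $Z(V)$ to relative error $\beta$.
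\end{proof}

\end{document}
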